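\documentclass[12pt]{amsart}
\usepackage[centering, hmargin=1in, vmargin=1in]{geometry}
\usepackage{amsmath, amssymb, mathrsfs, bm}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\BB}{\bm{\mathcal{B}}}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{conventions}{Conventions}
\newtheorem{example}[lemma]{Example}
\begin{document}

\title{Sharp bounds for syzygies from multigraded regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a globally generated line bundle on a projective variety in characteristic zero, and suppose that $B^{r}$ is regular with respect to $B$ for some $r \geq 1$. We prove that $B^{d}$ satisfies $(N_{2(d-r)+1})$ for all $d \geq r$, together with a multigraded version. This doubles the slope of the bounds of Gallego--Purnaprajna and Hering--Schenck--Smith. It is optimal for all $d \geq r \geq 2$, even among toric varieties.
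\end{abstract}

\maketitle

\section{Introduction}

The syzygies of a projective variety become simpler as its embedding becomes more positive, and one would like to know the exact rate at which this happens. Let $L$ be a globally generated line bundle on a projective variety $X$ over a field $\Bbbk$, and regard $R = \bigoplus_{j \geq 0} H^{0}(X, L^{j})$ as a module over $\Sym^{\bullet} H^{0}(X,L)$. The bundle $L$ satisfies \emph{$(N_{p})$} when $R$ is generated in degree zero and $\Tor_{i}(R, \Bbbk)$ is concentrated in degree $i+1$ for $1 \leq i \leq p$.

On a smooth curve of genus $g$, degree $2g+1+p$ suffices for $(N_{p})$ by \cite{GreenI}. In arbitrary dimension, the general effective criteria gain one linear step for each additional factor of a given line bundle. This is true of \cite{GreenII} for projective space, of \cite{EL, BL} for adjoint bundles, of \cite{Park, BCR} for high powers of a very ample bundle, and of \cite{GP, HSS, Dutta} for products of globally generated bundles. We show that, in the last setting, each factor contributes two steps, and that two is best possible.

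The hypotheses are expressed through the multigraded regularity of \cite{MS, HSS}. Let $B_{1}, \dotsc, B_{\ell}$ be globally generated line bundles on $X$. Write $B^{\bm{u}} := B_{1}^{u_{1}} \otimes \dotsb \otimes B_{\ell}^{u_{\ell}}$ and $|\bm{u}| := \sum u_{j}$, and put $\BB := \{ B^{\bm{u}} : \bm{u} \in \mathbb{N}^{\ell} \} \subset \Pic(X)$. A coherent sheaf $\mathscr{F}$ is \emph{$\OO_{X}$-regular}, or simply \emph{regular}, if $H^{i}(X, \mathscr{F} \otimes B^{-\bm{u}}) = 0$ whenever $\bm{u} \in \mathbb{N}^{\ell}$ and $|\bm{u}| = i > 0$.

\begin{theorem} \label{thm:main}
Let $\bm{w} \in \mathbb{N}^{\ell}$ satisfy $B^{\bm{w}} \otimes B_{j}^{-1} \in \BB$ for $1 \leq j \leq \ell$, as $\bm{w} = (1, \dotsc, 1)$ always does. Choose $\bm{w}_{1}, \bm{w}_{2}, \dotsc$ in $\bm{w} + \mathbb{N}^{\ell}$, with partial sums $\bm{m}_{i} := \bm{w}_{1} + \dotsb + \bm{w}_{i}$. If $B^{\bm{m}_{1}}$ is regular, then $B^{\bm{m}_{p}}$ satisfies $(N_{2p-1})$ for every $p \geq 1$.
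\end{theorem}

Theorem~1.1 in \cite{HSS} gives $(N_{p})$, assuming that $B^{\bm{w}_{i}} \otimes B_{j}^{-1} \in \BB$ for all $i$ and $j$. The two sets of hypotheses agree when $\ell = 1$, when the $B_{j}$ are linearly independent in $\Pic(X)$, and when the sequence has a smallest term. For linearly dependent $B_{j}$, their result also allows sequences with no common lower bound $\bm{w}$ as above, and we do not treat those. The case $\ell = 1$ of Theorem~\ref{thm:main} reads as follows.

\begin{corollary} \label{cor:power}
Let $B$ be a globally generated line bundle on $X$, and let $r \geq 1$ satisfy $H^{i}(X, B^{r-i}) = 0$ for all $i > 0$. Then $B^{d}$ satisfies $(N_{2(d-r)+1})$ for all $d \geq r$.
\end{corollary}

The bound in \cite{GP, HSS} is $(N_{d-r+1})$. Example~\ref{exa} shows that $(N_{2(d-r)+2})$ can fail for every pair $d \geq r \geq 2$. Particular varieties may of course do better. For $\OO_{\mathbb{P}^{n}}(d)$ with $d \geq 3$, our $(N_{2d-1})$ lies between the property $(N_{d+1})$ proved in \cite{BCR} and the property $(N_{3d-3})$ conjectured in \cite{OP}.

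For an ample line bundle $L$ on a toric variety of dimension $n \geq 3$, Ogata \cite{Ogata} shows that $L^{d}$ satisfies $(N_{d-n+2})$ when $d \geq n-1$. Our method improves this for every $d \geq n$, and the result is optimal for threefolds.

\begin{corollary} \label{cor:toric}
If $L$ is ample on a projective toric variety of dimension $n \geq 3$ and $d \geq n$, then $L^{d}$ satisfies $(N_{2(d-n)+3})$.
\end{corollary}

As in \cite{HSS}, the dimension can be replaced by a finer invariant. Write $r(L)$ for the number of integer roots of the Hilbert polynomial $h_{L}(d) := \chi(L^{d})$.

\begin{corollary} \label{cor:hilbert}
Let $L$ be globally generated on a projective toric variety, and put $r := \max\{\deg(h_{L}) - r(L), 1\}$. Then $L^{d}$ satisfies $(N_{2(d-r)+1})$ for all $d \geq r$. For each pair $d \geq r \geq 2$, this bound cannot be improved.
\end{corollary}

Adjoint bundles on toric varieties gain in the same way; for the bundles below, \cite{HSS} gives $(N_{p})$.

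\begin{corollary} \label{cor:canonical}
Let $X \not\cong \mathbb{P}^{n}$ be a Gorenstein projective toric variety of dimension $n$, and let $B_{1}, \dotsc, B_{\ell}$ generate the semigroup $\Nef(X)$ of nef line bundles. If $N$ and all the $L \otimes B_{j}^{-1}$ are nef, then $K_{X} \otimes L^{n+p} \otimes N$ satisfies $(N_{2p-1})$ for $p \geq 1$.
\end{corollary}

The proofs in \cite{GP, HSS} show that $H^{1}$ vanishes on twisted tensor powers of the kernel bundle $M_{L}$. In our range these groups need not vanish. We show instead that the relevant classes are multiples of untwisted classes, and such multiples die in the exterior power. This rests on a vanishing theorem for $H^{2}$ on projective space, proved in \S\ref{sec:kernel}.

\begin{conventions}
The field $\Bbbk$ is algebraically closed of characteristic zero, and $0 \in \mathbb{N}$. Varieties are integral and projective, with arbitrary singularities; toric varieties are normal. We write $\Sch_{\lambda}$ for the Schur functor of a partition $\lambda$, and $M_{L} := \Ker(H^{0}(X,L) \otimes \OO_{X} \to L)$ for a globally generated line bundle $L$.
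\end{conventions}

\section{Multigraded Castelnuovo-Mumford Regularity}

We need two facts about regularity. The first is Theorem~2.1 in \cite{HSS}.

\begin{theorem} \label{thm:Mumford}
Let $\mathscr{F}$ be a regular sheaf on $X$. Then
\begin{enumerate}
\item $\mathscr{F} \otimes B^{\bm{u}}$ is regular for all $\bm{u} \in \mathbb{N}^{\ell}$, and in particular $\mathscr{F}$ has no higher cohomology;
\item each map $H^{0}(\mathscr{F}) \otimes H^{0}(B_{j}) \to H^{0}(\mathscr{F} \otimes B_{j})$ is surjective;
\item $\mathscr{F}$ is globally generated if $\BB$ contains an ample line bundle.
\end{enumerate}
\end{theorem}

The second fact is the inductive argument of \cite{GP, HSS}, stated so as to allow incomplete linear series. A \emph{kernel bundle} is the kernel of a map $W \otimes \OO_{X} \to B^{\bm{v}}$, where $\bm{v} \in \mathbb{N}^{\ell}$ and $W$ is a finite-dimensional vector space whose image in $H^{0}(B^{\bm{v}})$ contains that of $\bigotimes_{j} H^{0}(B_{j})^{\otimes v_{j}}$.

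\begin{lemma} \label{lem:reg}
Let $A$ be a line bundle with $A \otimes B_{j}^{-1} \in \BB$ for all $j$. If $\mathscr{F}$ is regular and $G$ is a tensor product of $q$ kernel bundles, then $\mathscr{F} \otimes G \otimes A^{q}$ is regular, and $\mathscr{F} \otimes G \otimes A^{c}$ has no higher cohomology for $c \geq \max\{q-1, 0\}$.
\end{lemma}

\begin{proof}
By induction on $q$ and Theorem~\ref{thm:Mumford}.1, it suffices to treat $G = \Ker(W \otimes \OO_{X} \to B^{\bm{v}})$ and $c = 0$. Theorem~\ref{thm:Mumford} shows that $W \otimes H^{0}(\mathscr{F}) \to H^{0}(\mathscr{F} \otimes B^{\bm{v}})$ is surjective, so $\mathscr{F} \otimes G$ has no higher cohomology.

Given $|\bm{u}| = i > 0$, write $A \otimes B^{-\bm{u}} = B^{\bm{v}' - \bm{u}'}$ with $\bm{u}', \bm{v}' \in \mathbb{N}^{\ell}$ and $|\bm{u}'| = i-1$. If $i = 1$, then $H^{i}(\mathscr{F} \otimes G \otimes A \otimes B^{-\bm{u}})$ vanishes by the previous paragraph, applied to $\mathscr{F} \otimes B^{\bm{v}'}$. If $i \geq 2$, it lies between $H^{i-1}(\mathscr{F} \otimes B^{\bm{v} + \bm{v}' - \bm{u}'}) = 0$ and $W \otimes H^{i}(\mathscr{F} \otimes A \otimes B^{-\bm{u}}) = 0$.
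\end{proof}

\section{Kernel Bundles on Projective Space} \label{sec:kernel}

Let $P$ be a product of projective spaces. Regularity on $P$ refers to the hyperplane bundles of the factors, so $\OO_{P}$ is regular. Set $\OO(m) := \OO_{P}(m, \dotsc, m)$, $S^{m} := H^{0}(P, \OO(m))$ and $M_{m} := M_{\OO(m)}$.

A \emph{family} is a finite set $I$ with a positive integer $d_{b}$, its \emph{degree}, attached to each $b \in I$. We put
\[
F_{I} := \textstyle\bigotimes_{b \in I} M_{d_{b}} .
\]
By Lemma~\ref{lem:reg}, $F_{I}(|I|)$ is regular. A family is \emph{$d$-admissible} if all of its degrees are at least $d-1$, and at most $d$ of them equal $d-1$. This condition passes to subsets.

\begin{theorem} \label{thm:H2}
If $d \geq 2$ and $I$ is a $d$-admissible family with $|I| \leq 2d+1$, then $H^{2}(P, F_{I}) = 0$.
\end{theorem}

The proof is by induction on $d$. We show that $H^{2}(F_{I})$ is spanned by classes in which all but two of the tensor factors are divisible by a common linear form, and that such classes vanish. Until the last step of the proof, $P$ is a single projective space of positive dimension. We write $V := S^{1}$ and $E := M_{1} = \Omega_{P}(1)$.

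Let $\mathbb{G}$ be the Grassmannian of lines in $P$, with tautological sequence $0 \to \mathscr{R} \to V \otimes \OO \to \mathscr{Q} \to 0$, where $\mathscr{Q}$ has rank two. The point-line flag variety has projections $\alpha$ to $P$ and $\beta$ to $\mathbb{G}$, and it carries the line bundle $\Lambda := E/\mathscr{R}$. We use the following cases of Bott's theorem and its relative form; see \S4.1 in \cite{Weyman}.
\begin{enumerate}
\item[(B1)] If $c \geq 1$, $k \geq -1$ and $H^{c}(P, (\Sch_{\mu}E)(k)) \neq 0$, then $\mu_{c} \geq k+c+1$.
\item[(B2)] If $H^{0}(P, (\Sch_{\mu}E)(k)) \neq 0$, then $\mu_{1} \leq k$.
\item[(B3)] The bundle $\Sch_{\kappa}\mathscr{Q} \otimes \Sch_{\rho}\mathscr{R}$ has no higher cohomology if $\rho_{1} \leq \kappa_{2}+1$. Its space of sections is $\Sch_{(\kappa_{1}, \kappa_{2}, \rho)}V$ if $\rho_{1} \leq \kappa_{2}$.
\item[(B4)] We have $R\alpha_{*}(\Lambda^{a} \otimes \Sch_{\rho}\mathscr{R}) = \Sch_{(a,\rho)}E$ for $a \geq \rho_{1}$, and $R\beta_{*}(\Lambda^{a}(k)) = \Sch_{(a-1,k+1)}\mathscr{Q}[-1]$ for $a \geq k+2$.
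\end{enumerate}

In the next four lemmas, $I$ is any family, $q := |I|$ and $Y := \bigotimes_{b \in I} S^{d_{b}-1}$. Taking the tensor product of the Koszul resolutions
\[
\dotsb \longrightarrow \ext{2}E \otimes S^{d_{b}-2} \longrightarrow E \otimes S^{d_{b}-1} \longrightarrow M_{d_{b}} \longrightarrow 0
\]
gives a $\mathrm{GL}(V)$-equivariant resolution $K_{\bullet}$ of $F_{I}$ with $K_{0} = E^{\otimes I} \otimes Y$.

\begin{lemma} \label{lem:cover}
If $k \geq 0$ and $q \leq 2k+4$, then $H^{2}(F_{I}(k)) = 0$ and the map $H^{1}(E^{\otimes I}(k)) \otimes Y \to H^{1}(F_{I}(k))$ is surjective.
\end{lemma}

\begin{proof}
The term $K_{j}$ is a direct sum of bundles $\Sch_{\mu}E$ with $|\mu| = q+j$. If $c \geq \max\{2, j+1\}$, then $c(k+c+1) - j \geq 2k+5 > q$, so $H^{c}(K_{j}(k)) = 0$ by (B1). Both claims follow.
\end{proof}

\begin{lemma} \label{lem:span}
If $k \geq 0$ and $q \leq 2k+2$, then $H^{1}(F_{I}(k))$ is spanned by $S^{k+1} \cdot H^{1}(F_{I}(-1))$ and the products $H^{1}(F_{I \setminus C}(k-1)) \cdot H^{0}(F_{C}(1))$, where $C \subset I$ and $|C| = 2$.
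\end{lemma}

\begin{proof}
We may assume $q \geq 1$ and, by Lemma~\ref{lem:cover}, that $F_{I} = E^{\otimes I}$. Since $E^{\otimes I}$ is completely reducible, it is a split quotient of the direct sum of $\Sym^{q}E$ and the bundles $E^{\otimes (I \setminus C)} \otimes \ext{2}E$.

The sequence $0 \to \Sym^{q}E \to S^{q} \otimes \OO \to S^{q-1} \otimes \OO(1) \to 0$ shows that the graded module $\bigoplus_{t \geq -1} H^{1}((\Sym^{q}E)(t))$ is generated in degree $-1$. For the other summands, use the sequence $0 \to \ext{3}E \to \ext{3}V \otimes \OO \to (\ext{2}E)(1) \to 0$. It embeds the cokernel of
\[
H^{1}\bigl(E^{\otimes (I \setminus C)}(k-1)\bigr) \otimes \ext{3}V \longrightarrow H^{1}\bigl(E^{\otimes (I \setminus C)} \otimes (\ext{2}E)(k)\bigr)
\]
into $H^{2}(E^{\otimes (I \setminus C)} \otimes (\ext{3}E)(k-1))$. This group vanishes by (B1), because $q+1 < 2(k+2)$.
\end{proof}

Next we show that the representations occurring in $H^{1}$ have a long first row.

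\begin{lemma} \label{lem:row}
Let $k \geq 0$ and $q \leq 2k+2$. The representation $H^{1}(F_{I}(k))$ is a direct sum of modules $\Sch_{\lambda}V$. For each one that occurs, there is a subset $D \subset I$ with
\[
|D| = 2k+4-q \qquad \text{and} \qquad 2\lambda_{1} \geq 2k+2 + \textstyle\sum_{b \in D}(d_{b}-1).
\]
\end{lemma}

\begin{proof}
Put $\sigma := 2k+4-q \geq 2$. Let $T_{a} \subset H^{1}(F_{I}(k))$ be the sum of the images of $H^{1}(Z(k)) \otimes Y$, where $Z \cong \Sch_{\mu}E$ runs over the irreducible summands of $E^{\otimes I}$ with $\mu_{1} \leq a$. We have $T_{k+1} = 0$ by (B1), and $T_{q} = H^{1}(F_{I}(k))$ by Lemma~\ref{lem:cover}. So it suffices to study the contribution to $T_{a}/T_{a-1}$ of a partition $\mu = (a, \bar{\mu})$ of $q$ with $a \geq k+2$. Note that
\begin{equation} \label{eq:mu}
\mu_{2} + \sigma \leq q - a + \sigma \leq k+2 \leq a .
\end{equation}

Choose $D \subset I$ with $|D| = \sigma$, and a summand $\Sch_{(a-\sigma, \bar{\mu})}E$ of $E^{\otimes (I \setminus D)}$. By Pieri's rule, the product of this summand with $E^{\otimes D}$ contains exactly one copy $Z$ of $\Sch_{\mu}E$. The span of all the copies obtained in this way is stable under permutations of $I$. By Schur--Weyl duality, it is the whole isotypic component. We may therefore fix one such $Z$.

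Let $c \in D$. We have $Z \subset E \otimes Z_{c}$, where the first factor is the one indexed by $c$, and $Z_{c} \cong \Sch_{(a-1, \bar{\mu})}E$ is a summand of $E^{\otimes (I \setminus c)}$. All other summands of $E \otimes Z_{c}$ have first row $a-1$. Let $Y_{c}$ be obtained from $Y$ by replacing the factor $S^{d_{c}-1}$ with $S^{d_{c}-2}$, so there is a multiplication map $V \otimes Y_{c} \to Y$. On the summand $\ext{2}E \otimes Z_{c} \otimes Y_{c}$ of $K_{1}$, the component of the differential in $Z \otimes Y$ is induced by
\[
\psi_{c} \colon \ext{2}E \otimes Z_{c} \longrightarrow V \otimes E \otimes Z_{c} \longrightarrow V \otimes Z .
\]
Hence $H^{1}(Z(k)) \otimes Y \to T_{a}/T_{a-1}$ kills the image of $H^{1}(\ext{2}E \otimes Z_{c}(k)) \otimes Y_{c}$.

To identify this image, set $\mathscr{Z} := \Lambda^{a} \otimes \Sch_{\bar{\mu}}\mathscr{R}$, so that $Z = \alpha_{*}\mathscr{Z}$. On the flag variety, $Z_{c}$ surjects onto $\Lambda^{a-1} \otimes \Sch_{\bar{\mu}}\mathscr{R}$, and the map $\ext{2}E \to V \otimes \Lambda$ has image $\mathscr{R} \otimes \Lambda$. Thus the map adjoint to $\psi_{c}$ has image $\mathscr{R} \otimes \mathscr{Z} \subset V \otimes \mathscr{Z}$. By \eqref{eq:mu}, Pieri's rule and (B4), the bundle $\alpha_{*}(\mathscr{R} \otimes \mathscr{Z})$ is a sum of pairwise nonisomorphic irreducible homogeneous bundles. By adjunction, $\psi_{c}$ has a nonzero component in each of them. So $\psi_{c}$ is a split surjection onto $\alpha_{*}(\mathscr{R} \otimes \mathscr{Z})$.

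Put $\mathscr{V} := \Sch_{(a-1,k+1)}\mathscr{Q} \otimes \Sch_{\bar{\mu}}\mathscr{R}$. By (B4),
\[
H^{1}(Z(k)) = H^{0}(\mathbb{G}, \mathscr{V}) \qquad \text{and} \qquad H^{1}\bigl(\alpha_{*}(\mathscr{R} \otimes \mathscr{Z})(k)\bigr) = H^{0}(\mathbb{G}, \mathscr{R} \otimes \mathscr{V}).
\]
The contribution of $Z$ to $T_{a}/T_{a-1}$ is therefore a quotient of the cokernel of
\[
\textstyle\bigoplus_{c \in D} H^{0}(\mathscr{R} \otimes \mathscr{V}) \otimes Y_{c} \longrightarrow H^{0}(\mathscr{V}) \otimes Y .
\]
Tensor $\mathscr{V}$ with the Koszul resolutions $\ext{\bullet}\mathscr{R} \otimes S^{d_{c}-1-\bullet}$ of $\Sym^{d_{c}-1}\mathscr{Q}$ for all $c \in D$. The terms of the resulting complex are sums of bundles $\Sch_{(a-1,k+1)}\mathscr{Q} \otimes \Sch_{\rho}\mathscr{R}$ with $\rho_{1} \leq \mu_{2} + \sigma$. They have no higher cohomology, by \eqref{eq:mu} and (B3). Hence the cokernel equals
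\[
H^{0}\bigl(\mathscr{V} \otimes \textstyle\bigotimes_{c \in D} \Sym^{d_{c}-1}\mathscr{Q}\bigr) \otimes \bigotimes_{b \notin D} S^{d_{b}-1}.
\]
The first factor is a sum of modules $\Sch_{(\kappa_{1}, \kappa_{2}, \bar{\mu})}V$ with $\kappa_{1} + \kappa_{2} = a + k + \sum_{c \in D}(d_{c}-1)$. Every $\Sch_{\lambda}V$ in the product has $2\lambda_{1} \geq \kappa_{1} + \kappa_{2}$, and $a + k \geq 2k+2$.
\end{proof}

Let $\check{P}$ be the space of one-dimensional subspaces of $V$. Its tautological quotient bundle $\mathscr{U} := (V \otimes \OO)/\OO(-1)$ is dual to $\Omega_{\check{P}}(1)$, so (B2) gives
\begin{equation} \label{eq:dual}
\operatorname{Hom}\bigl(\Sch_{\lambda}\mathscr{U}, \OO_{\check{P}}(m)\bigr) = 0 \qquad \text{for } \lambda_{1} > m .
\end{equation}
A \emph{form of degree $m$ on} a vector space $T$ will mean a homogeneous polynomial map $V \to T^{*}$ of degree $m$. Equivalently, it is a morphism $T \otimes \OO_{\check{P}} \to \OO_{\check{P}}(m)$.

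\begin{lemma} \label{lem:div}
Let $\dim P \geq 2$, $k \geq 1$ and $q \leq 2k+2$. Assume that
\begin{equation} \label{eq:num}
\textstyle\sum_{b \in D}(d_{b}-3) > 2(m+q-3k-5) \quad \text{for all $D \subset I$ with $|D| \geq 2k+4-q$.}
\end{equation}
If $\eta$ is a form of degree $m$ on $H^{1}(F_{I}(k))$ and $\eta(s)$ kills $s \cdot H^{1}(F_{I}(k-1))$ for every $s \in V$, then $\eta = 0$.
\end{lemma}

\begin{proof}
The form $\eta$ defines a morphism $\mathscr{T} \to \OO_{\check{P}}(m)$, where $\mathscr{T}$ is the homogeneous bundle with fibre $H^{1}(F_{I}(k))/s \cdot H^{1}(F_{I}(k-1))$ at $[s]$. Lemma~\ref{lem:cover} gives $H^{2}(F_{I}(k-1)) = 0$. So this fibre is $H^{1}(H, F_{I}(k)|_{H})$, where $H \subset P$ is the hyperplane $s = 0$.

Let a superscript $H$ denote the bundles formed on the projective space $H$. The sequences
\[
0 \longrightarrow s \cdot S^{d_{b}-1} \otimes \OO_{H} \longrightarrow M_{d_{b}}|_{H} \longrightarrow M^{H}_{d_{b}} \longrightarrow 0
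\]
give a filtration of $F_{I}|_{H}$, invariant under the stabilizer of $H$. Its quotients are the bundles $F^{H}_{C} \otimes \bigotimes_{b \notin C} s \cdot S^{d_{b}-1}$ for $C \subset I$. Since $H^{2}(H, F^{H}_{C}(k)) = 0$ by Lemma~\ref{lem:cover}, each graded piece of the induced filtration of $H^{1}(H, F_{I}(k)|_{H})$ is a quotient of the corresponding $H^{1}$. Thus the graded pieces of $\mathscr{T}$ are quotients of direct sums of bundles $(\Sch_{\lambda}\mathscr{U})(-x)$, where $x := q - |C|$ and $\Sch_{\lambda}(V/\Bbbk s)$ occurs in $H^{1}(H, F^{H}_{C}(k))$.

Lemma~\ref{lem:row}, applied on $H$, provides $D \subset C$ with $|D| = 2k+4-q+x$ and
\[
2\lambda_{1} \geq 2k+2 + 2|D| + \textstyle\sum_{b \in D}(d_{b}-3) > 2(m+x).
\]
By \eqref{eq:dual}, no graded piece of $\mathscr{T}$ has a nonzero map to $\OO_{\check{P}}(m)$.
\end{proof}

Suppose that $J \subset I$ and $d_{b} \geq 2$ for all $b \in J$. Let $F_{I}^{J}$ be the bundle obtained from $F_{I}$ by lowering each degree indexed by $J$ by one. Multiplying each of these factors by $s \in V$ gives a map $s_{J} \colon F_{I}^{J} \to F_{I}$. The next lemma divides this map by $s$; a related division is used to construct Koszul cycles in \S4 of \cite{BCR}.

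\begin{lemma} \label{lem:norm}
If $|I \setminus J| \leq 2$ and $H^{2}(F_{I}^{J}(1)) = 0$, then $s_{J}$ induces the zero map on $H^{2}$ for every $s \in V$.
\end{lemma}

\begin{proof}
Put $G := F_{I \setminus J}$. As $G(2)$ is regular, $H^{2}(G) = H^{1}(G(1)) = 0$. Define vector bundles $Q'$ and $Q$ by the sequences
\[
0 \to F_{J}^{J} \to W' \otimes \OO \to Q' \to 0, \qquad 0 \to F_{J} \to W \otimes \OO \to Q \to 0,
\]
where $W' := \bigotimes_{b \in J} S^{d_{b}-1}$ and $W := \bigotimes_{b \in J} S^{d_{b}}$. Tensoring the first with $G$ shows that $H^{1}(Q' \otimes G) \to H^{2}(F_{I}^{J})$ is surjective and that $H^{1}(Q' \otimes G(1)) = 0$.

For $s \neq 0$, the map $s_{J}$ extends to a morphism between the two sequences. At a point where $s$ vanishes, it carries all of $W'$ into the fibre of $F_{J}$. Hence $Q' \to Q$ vanishes along the hyperplane $s = 0$, and it factors through $Q'(1)$. So $H^{1}(Q' \otimes G) \to H^{1}(Q \otimes G)$ is zero, and the naturality of the connecting maps finishes the proof.
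\end{proof}

In Step~3 below, we insert $s$ into the tensor factors one at a time. This is modelled on the raising operators in Ikenmeyer's proof \cite{Ikenmeyer} of McKay's propagation theorem.

\begin{proof}[Proof of Theorem~\ref{thm:H2}]
First let $P$ be a projective space; we may assume $\dim P \geq 2$. For $t \in \{0,1\}$, let $\Sigma(d,t)$ be the assertion that $H^{2}(F_{I}(t)) = 0$ for all $d$-admissible families with $|I| \leq 2(d+t)+1$. For $b \in I$ and $I' := I \setminus b$, there is an exact sequence
\begin{multline} \label{eq:les}
S^{d_{b}} \otimes H^{1}(F_{I'}(t)) \longrightarrow H^{1}(F_{I'}(d_{b}+t)) \longrightarrow H^{2}(F_{I}(t)) \\
\longrightarrow S^{d_{b}} \otimes H^{2}(F_{I'}(t)) \longrightarrow H^{2}(F_{I'}(d_{b}+t)).
\end{multline}
In Steps~1 and~2 we induct on $|I|$, the empty family being trivial. It is then enough to show, for one $b$, that the first map in \eqref{eq:les} is surjective.

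\smallskip
\emph{Step 1: $\Sigma(d,0)$ implies $\Sigma(d,1)$.} Take any $b \in I$. Since $|I'| \leq 2d+2 \leq 2(d_{b}+1)+2$, Lemma~\ref{lem:span} shows that $H^{1}(F_{I'}(d_{b}+1))$ is spanned by $S^{d_{b}+2} \cdot H^{1}(F_{I'}(-1))$ and the products $H^{1}(F_{I' \setminus C}(d_{b})) \cdot H^{0}(F_{C}(1))$. Applying $\Sigma(d,0)$ and \eqref{eq:les} to $I \setminus C$ gives $H^{1}(F_{I' \setminus C}(d_{b})) = S^{d_{b}} \cdot H^{1}(F_{I' \setminus C})$. So all of these classes lie in $S^{d_{b}} \cdot H^{1}(F_{I'}(1))$.

\smallskip
\emph{Step 2: $\Sigma(d,0)$ holds for $d = 2, 3$.} Choose $b$ with $k := d_{b}$ maximal. If $k \geq d$, then $|I'| \leq 2d \leq k+3$. If $k = d-1$, then admissibility gives $|I'| \leq k$. In both cases $|I'| \leq k+3 \leq 2k+2$. So Lemma~\ref{lem:span} applies to $H^{1}(F_{I'}(k))$, and then to each $H^{1}(F_{I' \setminus C}(k-1))$.

The products in the second application involve groups $H^{1}(F_{I''}(k-2))$ with $|I''| \leq k-1$, and these vanish by regularity. Hence $H^{1}(F_{I' \setminus C}(k-1)) = S^{k} \cdot H^{1}(F_{I' \setminus C}(-1))$. It follows that $H^{1}(F_{I'}(k)) = S^{k} \cdot H^{1}(F_{I'})$.

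\smallskip
\emph{Step 3: for $d \geq 4$, $\Sigma(d-1,0)$ and $\Sigma(d-1,1)$ imply $\Sigma(d,0)$.} Suppose that $\xi$ is a nonzero linear functional on $H^{2}(F_{I})$. Fix $b_{0} \in I$ of minimal degree, and let $I_{0}$ be the set of $b \neq b_{0}$ with $d_{b} = d-1$. Then $|I_{0}| \leq d-1$. Consequently, lowering the degrees indexed by any $J \subset I \setminus b_{0}$ produces a $(d-1)$-admissible family. For such a $J$, the rule $\xi_{J}(s) := \xi \circ s_{J}$ defines a form of degree $m := |J|$ on $H^{2}(F_{I}^{J})$.

\smallskip
\noindent\textbf{Claim.} \emph{Let $J \subset K \subset I$ and $b \in K \setminus J$. Assume either that $m \leq d-2$, or that $d_{b} \geq d$ and $m \leq 2d-2$. Let $\eta$ be a form of degree $m$ on $H^{2}(F_{K}^{J})$ such that $\eta(s) \circ s_{\{b\}} = 0$ for all $s$. Then $\eta$ descends to a form on $S^{d_{b}} \otimes H^{2}(F_{K \setminus b}^{J})$.}

\smallskip
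To prove this, put $k := d_{b} \geq d-1$ and $q := |K \setminus b| \leq 2d \leq 2k+2$. By \eqref{eq:les} and Lemma~\ref{lem:cover}, the sequence
\begin{equation} \label{eq:right}
H^{1}(F_{K \setminus b}^{J}(k)) \longrightarrow H^{2}(F_{K}^{J}) \longrightarrow S^{k} \otimes H^{2}(F_{K \setminus b}^{J}) \longrightarrow 0
\end{equation}
is exact. For the same reason, so is the analogous sequence in which one more degree is lowered, and multiplication by $s$ maps that sequence to \eqref{eq:right}. Lowering $d_{b}$, we see that the pullback of $\eta(s)$ to the first term kills $s \cdot H^{1}(F_{K \setminus b}^{J}(k-1))$. By Lemma~\ref{lem:div}, it remains to check \eqref{eq:num} for the lowered family on $K \setminus b$.

That family is $(d-1)$-admissible. So the left side of \eqref{eq:num} is at least $-3$ when $d = 4$, and at least $(d-5)|D| \geq 0$ when $d \geq 5$. If $m \leq d-2$, the right side is at most $-8$. If $k \geq d$ and $m \leq 2d-2$, the right side is at most $2d-14$, and $|D| \geq 4$. In this case \eqref{eq:num} follows from $-3 > -6$ when $d = 4$, and from $4(d-5) > 2d-14$ when $d \geq 5$. The claim is proved.

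\smallskip
We now show that $\xi_{I_{0}} \neq 0$. Otherwise, there are $J \subsetneq I_{0}$ and $b \in I_{0} \setminus J$ with $\xi_{J} \neq 0$ and $\xi_{J \cup b} = 0$. Here $m \leq d-2$, so $\xi_{J}$ descends to $S^{d-1} \otimes H^{2}(F_{I \setminus b}^{J})$. By the lowered version of \eqref{eq:right}, its value at $s$ kills $s \cdot S^{d-2} \otimes H^{2}(F_{I \setminus b}^{J})$. This yields a nonzero map $\Sym^{d-1}\mathscr{U} \to \OO_{\check{P}}(m)$, contrary to \eqref{eq:dual}.

Choose $J$ maximal subject to $I_{0} \subset J \subset I \setminus b_{0}$ and $\xi_{J} \neq 0$. Suppose that $I \setminus (J \cup b_{0})$ contains distinct elements $b$ and $b'$. Both have degree at least $d$, and $m \leq |I| - 3 \leq 2d-2$. By maximality and the claim, $\xi_{J}$ descends to $S^{d_{b}} \otimes H^{2}(F_{I \setminus b}^{J})$. Evaluating on a suitable element of $S^{d_{b}}$ gives a nonzero form $\eta$ on $H^{2}(F_{I \setminus b}^{J})$. Since $\xi_{J \cup b'} = 0$, the version of \eqref{eq:right} with $d_{b'}$ lowered shows that $\eta(s) \circ s_{\{b'\}} = 0$. A second use of the claim gives $H^{2}(F^{J}_{I \setminus \{b,b'\}}) \neq 0$, which contradicts $\Sigma(d-1,0)$.

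Therefore $|I \setminus J| \leq 2$. But $H^{2}(F_{I}^{J}(1)) = 0$ by $\Sigma(d-1,1)$, so Lemma~\ref{lem:norm} gives $\xi_{J} = 0$. This contradiction completes Step~3. Steps~1--3 prove the theorem for a single projective space.

\smallskip
\emph{Step 4: products.} Let $P = P_{1} \times \dotsb \times P_{h}$ and $I \neq \varnothing$. Evaluating sections on the factors $P_{h}, \dotsc, P_{1}$ in turn gives a filtration of $M_{m}$. Its $j$-th quotient is a direct sum of copies of
\[
\OO_{P_{1}} \boxtimes \dotsb \boxtimes \OO_{P_{j-1}} \boxtimes M_{m}^{P_{j}} \boxtimes \OO_{P_{j+1}}(m) \boxtimes \dotsb \boxtimes \OO_{P_{h}}(m).
\]
Hence $F_{I}$ is filtered by sums of external products of bundles $F_{I_{j}}^{P_{j}}(t_{j})$. Here $I = I_{1} \sqcup \dotsb \sqcup I_{h}$, and $t_{j}$ is the sum of the degrees in $I_{1} \cup \dotsb \cup I_{j-1}$.

Let $i$ be the first index with $I_{i} \neq \varnothing$, so that $t_{i} = 0$. If $|I_{i}| = 1$, the $i$-th factor has no cohomology at all. If $|I_{i}| \geq 2$, then $t_{j} \geq 2d-2 \geq |I_{j}| - 1$ for $j > i$, so by Lemma~\ref{lem:reg} only the $i$-th factor can have higher cohomology. Its $H^{2}$ vanishes by the case already proved. The K\"unneth formula now shows that every graded piece has $H^{2} = 0$.
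\end{proof}

\section{Proof of Main Theorem}

We use the standard criterion that $L$ satisfies $(N_{p})$ as soon as $H^{1}(X, \ext{q}M_{L} \otimes L^{j}) = 0$ for all $q \leq p+1$ and $j \geq 1$; see \S3 in \cite{HSS}. The essential case is $j = 1$, and the following proposition relates it to Theorem~\ref{thm:H2}. We keep the notation $P$, $S^{m}$ and $M_{m}$ from the start of \S\ref{sec:kernel}.

\begin{proposition} \label{prop:transfer}
Let $\pi \colon X \to P$ be a morphism, let $A := \pi^{*}\OO(1)$, and let $d > e \geq 1$. Let $L$ be a line bundle such that $L \otimes A^{-d}$ is globally generated. Put
\[
U := H^{0}(L \otimes A^{-e}), \quad U' := H^{0}(L \otimes A^{-d}), \quad M' := \Ker(U' \otimes S^{d} \otimes \OO_{X} \to L).
\]
Assume that the natural maps
\begin{enumerate}
\item $U \otimes S^{e} \to H^{0}(X,L)$, and
\item $U \otimes H^{1}\bigl(P, (U' \otimes M_{d})^{\otimes i}(e)\bigr) \to H^{1}(X, \ext{i}M' \otimes L)$ for $0 \leq i \leq 2e+2$,
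\end{enumerate}
are surjective. Then $H^{1}(X, \ext{q}M_{L} \otimes L) = 0$ for $q \leq 2e+2$.
\end{proposition}

\begin{proof}
Set $W_{1} := U \otimes S^{e}$, $W := (U' \otimes S^{d}) \oplus W_{1}$ and $M := \Ker(W \otimes \OO_{X} \to L)$. By (1), $M_{L}$ is a direct summand of $M$, so it suffices to show that $H^{1}(\ext{q}M \otimes L) = 0$.

The sequence $0 \to M' \to M \to W_{1} \otimes \OO_{X} \to 0$ gives a filtration $0 = \Phi_{-1} \subset \Phi_{0} \subset \dotsb \subset \Phi_{q} = \ext{q}M$, with $\Phi_{j}/\Phi_{j-1} = \ext{i}M' \otimes \ext{j}W_{1}$ for $i := q-j$. We will show, for each $j$, that $H^{1}(\Phi_{j} \otimes L)$ and $H^{1}(\Phi_{j-1} \otimes L)$ have the same image in $H^{1}(\ext{q}M \otimes L)$. If $i \leq e+1$, the source of (2) vanishes by Lemma~\ref{lem:reg}. Then $H^{1}(\ext{i}M' \otimes L) = 0$ and there is nothing more to prove.

Assume that $i \geq e+2$, so $j \leq e$. Consider the bundle
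\[
G := (U' \otimes M_{d})^{\otimes i} \otimes (U \otimes M_{e})^{\otimes j}
\]
on $P$. Exterior multiplication gives a map $G \to \ext{q}W \otimes \OO_{P}$, whose pullback to $X$ lands in $\Phi_{j}$. Multiplying by the sections in $W_{1}$, we obtain
\[
\theta \colon W_{1} \otimes H^{1}(P, G) \longrightarrow H^{1}(X, \Phi_{j} \otimes L).
\]
The composite of $\theta$ with the map to $H^{1}((\Phi_{j}/\Phi_{j-1}) \otimes L)$ factors as
\begin{multline*}
U \otimes S^{e} \otimes H^{1}(G) \longrightarrow U \otimes H^{1}(G(e)) \longrightarrow U \otimes H^{1}\bigl((U' \otimes M_{d})^{\otimes i}(e)\bigr) \otimes W_{1}^{\otimes j} \\
\longrightarrow H^{1}(\ext{i}M' \otimes L) \otimes \ext{j}W_{1}.
\end{multline*}
All three arrows are surjective. For the first, the family with $i$ degrees equal to $d$ and $j+1$ degrees equal to $e$ is $(e+1)$-admissible, and it has $q+1 \leq 2(e+1)+1$ elements. So $H^{2}(G \otimes M_{e}) = 0$ by Theorem~\ref{thm:H2}. For the second, replace the factors $M_{e}$ by $S^{e} \otimes \OO_{P}$ one at a time. Each cokernel embeds in a sum of groups $H^{1}(F_{I}(2e))$ with $|I| \leq 2e+1$, and these vanish by Lemma~\ref{lem:reg}. The third arrow is surjective by (2). Hence $H^{1}(\Phi_{j} \otimes L)$ is spanned by the images of $\theta$ and of $H^{1}(\Phi_{j-1} \otimes L)$.

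It remains to see that the image of $\theta$ dies in $H^{1}(\ext{q}M \otimes L)$. Let $\partial \colon \ext{q+1}W \otimes \OO_{X} \to \ext{q}M \otimes L$ be the Koszul differential. For $w \in W$, multiplication by $w$ on $\ext{q}M$ is the map $\omega \mapsto \partial(w \wedge \omega)$. Its composite with $\pi^{*}G \to \ext{q}M$ therefore factors through the pullback of a map $G \to \ext{q+1}W \otimes \OO_{P}$. Since $H^{1}(P, \OO_{P}) = 0$, every class coming from $H^{1}(P,G)$ is sent to zero.
\end{proof}

Hypothesis (2) can be checked by regularity alone. The next lemma is in the spirit of Park's comparison \cite{Park} of a variety with its ambient space.

\begin{lemma} \label{lem:sheaf}
Let $\mathscr{N}$ be a globally generated coherent sheaf on $P$, let $\mathscr{K}$ be the kernel of $H^{0}(\mathscr{N}) \otimes \OO_{P} \to \mathscr{N}$, and let $d > e \geq 1$. If $\mathscr{K}(d-e)$ is regular and $H^{2}(\mathscr{K}(e)) = 0$, then
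\[
H^{0}(\mathscr{N}) \otimes H^{1}(M_{d}^{\otimes i}(e)) \longrightarrow H^{1}(M_{d}^{\otimes i} \otimes \mathscr{N}(e))
\]
is surjective for $0 \leq i \leq 2e+2$.
\end{lemma}

\begin{proof}
It suffices to show that $H^{2}(M_{d}^{\otimes i} \otimes \mathscr{K}(e)) = 0$, which is assumed for $i = 0$. For $i \geq 1$, this group lies between $H^{1}(M_{d}^{\otimes (i-1)} \otimes \mathscr{K}(d+e))$ and $S^{d} \otimes H^{2}(M_{d}^{\otimes (i-1)} \otimes \mathscr{K}(e))$. The former vanishes by Lemma~\ref{lem:reg} with $c = 2e$, and the latter by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $p = 1$ is contained in Theorem~1.1 of \cite{HSS}, so assume that $e := p-1 \geq 1$. Set
\[
L := B^{\bm{m}_{p}}, \qquad A := B^{\bm{w}}, \qquad L_{0} := L \otimes A^{-e}, \qquad N := L \otimes A^{-p}.
\]
Then $N \in \BB$, and $L_{0} \in B^{\bm{m}_{1}} \otimes \BB$ is regular. For $j \geq 2$ we have $L^{j} = L_{0} \otimes N \otimes L^{j-2} \otimes A^{2e+1}$. Since $\ext{q}M_{L}$ is a summand of $M_{L}^{\otimes q}$, Lemma~\ref{lem:reg} gives $H^{1}(\ext{q}M_{L} \otimes L^{j}) = 0$ for $q \leq 2e+2 = 2p$.

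For $j = 1$, we apply Proposition~\ref{prop:transfer} with $d = p$. Let $P$ be the product of $w_{j}$ copies of $\mathbb{P}(H^{0}(B_{j})^{*})$ for each $j$, where $\bm{w} = (w_{1}, \dotsc, w_{\ell})$. The natural morphism $\pi \colon X \to P$ has $\pi^{*}\OO(1) = A$. Hypothesis (1) follows from Theorem~\ref{thm:Mumford}, applied to $L_{0}$.

Because $L_{0} \otimes A^{m}$ has no higher cohomology for $m \geq 0$, the Leray spectral sequence and Serre's theorems give $R^{i}\pi_{*}L_{0} = 0$ for $i > 0$. Thus $\mathscr{N} := \pi_{*}L_{0}$ is regular on $P$, and hence globally generated. Define $\mathscr{K}$ as in Lemma~\ref{lem:sheaf}. Let $\bm{1} := (1, \dotsc, 1)$, and let $\bm{u}$ be a nonnegative multidegree on $P$ with $|\bm{u}| = i > 0$. Then $H^{i}(\OO_{P}(\bm{1} - \bm{u})) = 0$, so $H^{i}(\mathscr{K}(\bm{1} - \bm{u}))$ is the cokernel of
\[
H^{0}(\mathscr{N}) \otimes H^{i-1}(\OO_{P}(\bm{1} - \bm{u})) \longrightarrow H^{i-1}(\mathscr{N}(\bm{1} - \bm{u})).
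\]
By Theorem~\ref{thm:Mumford}, this map is surjective for $i = 1$, and its target is zero for $i \geq 2$. So $\mathscr{K}(1)$ is regular, and in particular $H^{2}(\mathscr{K}(e)) = 0$. Lemma~\ref{lem:sheaf} and the projection formula now show that the source of (2) surjects onto $H^{1}(X, \ext{i}(U' \otimes \pi^{*}M_{p}) \otimes L)$ for $i \leq 2e+2$.

Finally, there is an exact sequence
\[
0 \longrightarrow U' \otimes \pi^{*}M_{p} \longrightarrow M' \longrightarrow M_{N} \otimes A^{p} \longrightarrow 0 .
\]
So the quotient of $\ext{i}M' \otimes L$ by $\ext{i}(U' \otimes \pi^{*}M_{p}) \otimes L$ is filtered by the bundles
\[
L_{0} \otimes \ext{i-c}(U' \otimes \pi^{*}M_{p}) \otimes \ext{c}M_{N} \otimes A^{e+pc} \qquad (1 \leq c \leq i).
\]
Both $\pi^{*}M_{p}$ and $M_{N}$ are kernel bundles, and $e + pc \geq 2e+1 \geq i-1$. By Lemma~\ref{lem:reg}, each of these bundles has $H^{1} = 0$. This establishes hypothesis (2), and the theorem follows.
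\end{proof}

\section{Applications to Toric Varieties}

Two standard facts about a projective toric variety will be used. Nef line bundles are globally generated and have no higher cohomology. If $K_{X}$ is a line bundle and $L$ is ample, then $K_{X} \otimes L$ has no higher cohomology. See \cite{Mustata} for both.

\begin{proof}[Proof of Corollary~\ref{cor:toric}]
Put $e := d-n+1 \geq 1$; we must show that $L^{d}$ satisfies $(N_{2e+1})$. The bundle $L^{n}$ is regular with respect to $L$. For $j \geq 2$ we have $jd - n \geq 2e+n-2 \geq 2e+1$, so Lemma~\ref{lem:reg} gives $H^{1}(\ext{q}M_{L^{d}} \otimes L^{jd}) = 0$ for $q \leq 2e+2$.

For $j = 1$, we apply Proposition~\ref{prop:transfer} to $L^{d}$ and the finite morphism $\pi \colon X \to P := \mathbb{P}(H^{0}(L)^{*})$. Here $U' = \Bbbk$ and $M' = \pi^{*}M_{d}$. The map $H^{0}(L^{m}) \otimes H^{0}(L) \to H^{0}(L^{m+1})$ is surjective for all $m \geq n-1$; see \cite{EW} and \S1.3 in \cite{BGT}. This gives hypothesis (1). It also shows that $\mathscr{N} := \pi_{*}L^{n-1}$ is globally generated and that $H^{1}(\mathscr{K}(1)) = 0$, with $\mathscr{K}$ as in Lemma~\ref{lem:sheaf}.

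For $i \geq 2$, the group $H^{i}(\mathscr{K}(2-i))$ is a quotient of $H^{i-1}(X, L^{n+1-i}) = 0$. Hence $\mathscr{K}(2)$ is regular, and $H^{2}(\mathscr{K}(e)) = 0$. Since $d - e = n-1 \geq 2$, Lemma~\ref{lem:sheaf} gives hypothesis (2).
\end{proof}

Our optimality statements all come from one family of double covers. We use Theorem~1.1 in \cite{EGHP}: if $X \subset \mathbb{P}^{m}$ satisfies $(N_{p})$ with $p \geq 1$, and a linear space $\Pi$ of dimension at most $p$ meets $X$ in a finite scheme, then that scheme has length at most $\dim \Pi + 1$.

\begin{example} \label{exa}
Fix $d \geq r \geq 2$. Let $(X,L)$ be the polarized toric variety of the simplex spanned by the standard basis vectors in the lattice $\mathbb{Z}^{2r} + \mathbb{Z}(\frac{1}{2}, \dotsc, \frac{1}{2})$. It has dimension $2r-1$, and its section ring is
\[
\Bbbk[x_{1}, \dotsc, x_{2r}, z]/(z^{2} - x_{1} \dotsm x_{2r}), \qquad \deg x_{i} = 1, \quad \deg z = r .
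\]
The first dilate of the simplex with an interior lattice point is the $r$-th. By Ehrhart reciprocity, $r(L) = r-1$, so $\deg(h_{L}) - r(L) = r$.

The bundle $L$ presents $X$ as a double cover of $\mathbb{P}^{2r-1}$, and $L^{d}$ is very ample. The preimage $C$ of a general line is a smooth curve of genus $r-1$ with $K_{C} \cong L^{r-2}|_{C}$. Its section ring is a quotient of the ring above, so $H^{0}(X, L^{d}) \to H^{0}(C, L^{d}|_{C})$ is surjective.

Let $\Gamma \subset C$ be the preimage of $d-r+2$ general points of the line. It consists of $2(d-r)+4$ points, and $L^{d}|_{C}(-\Gamma) \cong K_{C}$. In the embedding by $L^{d}$, the span $\Pi$ of $\Gamma$ therefore has dimension
\[
h^{0}(L^{d}|_{C}) - h^{0}(K_{C}) - 1 = (2d-r+2) - (r-1) - 1 = 2(d-r)+2 .
\]
The curve $C$ is cut out by sections of $L^{d}$, and $K_{C}$ is globally generated, so $X \cap \Pi$ is supported on $\Gamma$. Hence $L^{d}$ does not satisfy $(N_{2(d-r)+2})$.

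The case $r = 2$ shows that Corollary~\ref{cor:toric} is optimal for $n = 3$ and every $d$. The same argument applies to the curve $C$ itself, on which $H^{1}(L^{r-1}|_{C}) = 0$. So Corollary~\ref{cor:power} is optimal for smooth varieties as well.
\end{example}

\begin{proof}[Proof of Corollary~\ref{cor:hilbert}]
Lemma~4.1 in \cite{HSS} states that $L^{\deg(h_{L}) - r(L)}$ is regular with respect to $L$. Hence so is $L^{r}$, and Corollary~\ref{cor:power} applies. Example~\ref{exa} gives the last assertion.
\end{proof}

For adjoint bundles we follow \cite{HSS} in using Corollary~0.2 of \cite{Fujino}. It implies that $K_{X} \otimes L^{n}$ is nef for every ample line bundle $L$ on an $n$-dimensional Gorenstein projective toric variety $X \not\cong \mathbb{P}^{n}$.

\begin{proof}[Proof of Corollary~\ref{cor:canonical}]
The bundle $L^{\ell}$ is the product of the ample bundle $B_{1} \otimes \dotsb \otimes B_{\ell}$ with a nef bundle, so $L$ is ample. We can thus choose $\bm{w}, \bm{v} \in \mathbb{N}^{\ell}$ with $B^{\bm{w}} = L$ and $B^{\bm{v}} = K_{X} \otimes L^{n} \otimes N$. For $\bm{u} \in \mathbb{N}^{\ell}$ with $|\bm{u}| \leq n$, the bundle $L^{n+1} \otimes N \otimes B^{-\bm{u}}$ is ample. Hence $B^{\bm{w} + \bm{v}}$ is regular. Now apply Theorem~\ref{thm:main} with $\bm{w}_{1} = \bm{w} + \bm{v}$ and $\bm{w}_{i} = \bm{w}$ for $i \geq 2$.
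\end{proof}

\begin{thebibliography}{EGHP}

\bibitem[BL]{BL} P.~Bangere and J.~Lacini, \emph{Syzygies of adjoint linear series on projective varieties}, arXiv:2302.02517.

\bibitem[BCR]{BCR} W.~Bruns, A.~Conca and T.~R\"omer, \emph{Koszul homology and syzygies of Veronese subalgebras}, Math. Ann. \textbf{351} (2011), 761--779.

\bibitem[BGT]{BGT} W.~Bruns, J.~Gubeladze and N.~V. Trung, \emph{Normal polytopes, triangulations, and Koszul algebras}, J. Reine Angew. Math. \textbf{485} (1997), 123--160.

\bibitem[D]{Dutta} R.~Dutta, \emph{Cohomology vanishing, Koszul cohomology and multigraded regularity on projective varieties}, arXiv:2608.06598.

\bibitem[EL]{EL} L.~Ein and R.~Lazarsfeld, \emph{Syzygies and Koszul cohomology of smooth projective varieties of arbitrary dimension}, Invent. Math. \textbf{111} (1993), 51--67.

\bibitem[EGHP]{EGHP} D.~Eisenbud, M.~Green, K.~Hulek and S.~Popescu, \emph{Restricting linear syzygies: algebra and geometry}, Compos. Math. \textbf{141} (2005), 1460--1478.

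\bibitem[EW]{EW} G.~Ewald and U.~Wessels, \emph{On the ampleness of invertible sheaves in complete projective toric varieties}, Results Math. \textbf{19} (1991), 275--278.

\bibitem[F]{Fujino} O.~Fujino, \emph{Notes on toric varieties from Mori theoretic viewpoint}, Tohoku Math. J. \textbf{55} (2003), 551--564.

\bibitem[GP]{GP} F.~J. Gallego and B.~P. Purnaprajna, \emph{Projective normality and syzygies of algebraic surfaces}, J. Reine Angew. Math. \textbf{506} (1999), 145--180.

\bibitem[G1]{GreenI} M.~Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. \textbf{19} (1984), 125--171.

\bibitem[G2]{GreenII} M.~Green, \emph{Koszul cohomology and the geometry of projective varieties II}, J. Differential Geom. \textbf{20} (1984), 279--289.

\bibitem[HSS]{HSS} M.~Hering, H.~Schenck and G.~G. Smith, \emph{Syzygies, multigraded regularity and toric varieties}, Compos. Math. \textbf{142} (2006), 1499--1506; arXiv:math/0502240.

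\bibitem[I]{Ikenmeyer} C.~Ikenmeyer, \emph{On McKay's propagation theorem for the Foulkes conjecture}, arXiv:1509.04957.

\bibitem[MS]{MS} D.~Maclagan and G.~G. Smith, \emph{Multigraded Castelnuovo-Mumford regularity}, J. Reine Angew. Math. \textbf{571} (2004), 179--212.

\bibitem[M]{Mustata} M.~Musta\c{t}\u{a}, \emph{Vanishing theorems on toric varieties}, Tohoku Math. J. \textbf{54} (2002), 451--470.

\bibitem[O]{Ogata} S.~Ogata, \emph{On higher syzygies of projective toric varieties}, Math. J. Okayama Univ. \textbf{48} (2006), 47--55.

\bibitem[OP]{OP} G.~Ottaviani and R.~Paoletti, \emph{Syzygies of Veronese embeddings}, Compositio Math. \textbf{125} (2001), 31--37.

\bibitem[P]{Park} E.~Park, \emph{Some effects of Veronese map on syzygies of projective varieties}, arXiv:math/0509710.

\bibitem[W]{Weyman} J.~Weyman, \emph{Cohomology of vector bundles and syzygies}, Cambridge Tracts in Mathematics \textbf{149}, Cambridge University Press, 2003.

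\end{thebibliography}

\end{document}
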